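\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\nc}{\newcommand}
\nc{\Z}{\mathbb{Z}}\nc{\Q}{\mathbb{Q}}\nc{\R}{\mathbb{R}}
\nc{\g}{\mathfrak{g}}\nc{\n}{\mathfrak{n}}
\nc{\al}{\alpha}\nc{\La}{\Lambda}\nc{\ep}{\varepsilon}
\nc{\te}{\tilde e}\nc{\tf}{\tilde f}\nc{\one}{\mathbf{1}}
\nc{\Gup}{\mathrm{G}^{\mathrm{up}}}\nc{\tGup}{\widetilde{\mathrm{G}}^{\mathrm{up}}}
\nc{\tA}{\widetilde{A}}\nc{\LB}{\widetilde{B}}
\nc{\cL}{\mathcal{L}}\nc{\cC}{\mathcal{C}}\nc{\tcC}{\widetilde{\mathcal{C}}}
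\nc{\dual}{\mathscr{D}}\nc{\cdual}{\mathcal{D}}
\nc{\qmD}{\mathsf{D}}\nc{\weyl}{\mathsf{W}}\nc{\cmC}{\mathsf{C}}\nc{\bR}{\mathsf{k}}
\nc{\bfi}{\mathbf{i}}\nc{\bfa}{\mathbf{a}}\nc{\bfb}{\mathbf{b}}\nc{\bfc}{\mathbf{c}}
\nc{\bfe}{\mathbf{e}}\nc{\bfm}{\mathbf{m}}\nc{\bfs}{\mathbf{s}}
\nc{\wt}{\operatorname{wt}}\nc{\Newt}{\operatorname{Newt}}
\nc{\STR}{\mathrm{STR}}\nc{\PBW}{\mathrm{PBW}}
\nc{\eqq}{\equiv_q}
\nc{\bni}{\begin{enumerate}[label=\rm(\roman*)]}
\nc{\bna}{\begin{enumerate}[label=\rm(\alph*)]}
\nc{\ee}{\end{enumerate}}
\renewcommand{\le}{\leqslant}\renewcommand{\ge}{\geqslant}

\title[Newton polytopes and imaginary elements]{Newton polytopes and imaginary elements\\ for quantum groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Newton polytopes of dual canonical basis elements, and of simple modules over quiver Hecke algebras, under Feigin homomorphisms. In every symmetrizable type, we prove that the polytope depends only on the underlying crystal element, that its vertices have coefficient one, and that it satisfies a saturation property. We deduce a necessary and sufficient condition for an element $x$ to be real in terms of the quantum twist automorphism $\eta_w$: the origin must be a vertex of $\Newt(x)+\Newt(\eta_w(x))$. As applications, all multiples of an imaginary element are imaginary, and each real element is the class of a simple module over every quiver Hecke algebra of the given type.
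\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a symmetrizable generalized Cartan matrix $\cmC$, with quantum group $U_q(\g)$ and Weyl group $\weyl$. The graded dual $A_q(\n)$ of $U_q^-(\g)$ has the \emph{dual canonical basis} $\Gup(\infty)=\{\Gup(b)\}$, indexed by the crystal $B(\infty)$. For $w\in\weyl$, a subset $\Gup(w)$ is a basis of the \emph{quantum unipotent coordinate ring} $A_q(\n(w))$. The simple modules $\cL(b)$ over a \emph{quiver Hecke algebra} $R$ give a second basis with the same index set. The two bases agree if $R$ is symmetric and of characteristic zero (\cite{VV11,R12}), and they differ in general.

A basis element is \emph{real} if its square is again a basis element up to a power of $q$, and \emph{imaginary} otherwise. Cluster monomials are real (\cite{KKKO18,Qin20}), and the \emph{reachability conjecture} predicts that there are no other real elements (\cite{HL16,Qin20A}). Sakamoto \cite{Saka26} has proved its monoidal form for acyclic cluster algebras. Behind this conjecture lies the problem of recognizing the imaginary elements.

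The first ones were found by Leclerc \cite{Lec03}. In type $A$, Lapid and M\'inguez \cite{LM18} decided reality for regular multisegments, and Droschl \cite{Dro26} recently showed that rigid components of Lusztig's nilpotent varieties give real elements. For general $\cmC$, Lee and Park \cite{LP26} brought in the \emph{quantum twist automorphism} $\eta_w$ of Kimura and Oya \cite{KiOy21}. They showed that a non-frozen element fixed by $\eta_w$ up to frozen variables is imaginary, and used this to build one-parameter families in all finite types. They also pointed out that not every imaginary element is of this kind.

In this paper, we show that the twist detects \emph{all} imaginary elements, in every symmetrizable type. The proof rests on a structure theorem for the two bases. For a word $\bfi=(i_1,\ldots,i_r)$ and $f\in A_q(\n)$, consider the polynomial
$$
\Phi_\bfi(f)=\sum_{\bfa}\bigl\langle f,\,f_{i_1}^{(a_1)}\cdots f_{i_r}^{(a_r)}\bigr\rangle\,t^{\bfa}
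$$
and its Newton polytope $\Newt(f)\subset\R^r$. Theorem \ref{Thm: Newton} says the following, for arbitrary $\cmC$, $\bfi$ and $R$.
\bna
\item $\Gup(b)$ and $\cL(b)$ have the same Newton polytope $\Newt(b)$.
\item In both cases, every vertex has coefficient $1$.
\item The vertex of $\Newt(b)$ in any fixed generic direction determines $b$.
\item The $k$-th multiple $b^{[k]}$ of $b$ satisfies $\Newt(b^{[k]})=k\Newt(b)$.
\ee
Now take for $\bfi$ a reduced word of $w$. Our main result (Theorem \ref{Thm: main}) is that, for $x\in\Gup(w)$,
$$
x\text{ is real}\quad\Longleftrightarrow\quad 0\text{ is a vertex of }\Newt(x)+\Newt(\eta_w(x)).
$$
The right-hand side makes no reference to a basis. In fact, any element of $A_q(\n(w))$ satisfying it is a scalar multiple of a real element of $\Gup(w)$.

This has several consequences. An element $b$ is imaginary if and only if $b^{[k]}$ is, so every imaginary element generates a one-parameter family (Corollary \ref{Cor: multiples}). In \cite{LP26} such families are obtained for twist-stable elements of finite type. One vertex of the polytope can be read off from the crystal, which gives an explicit quadratic inequality between the PBW and string data of a real element (Corollary \ref{Cor: crystal}). Finally, a real element is the class of a simple module over every quiver Hecke algebra of type $\cmC$, and every real simple module with an affinization arises in this way (Theorem \ref{Thm: QHA}). For cluster monomials of symmetric type, the independence of the characteristic is due to McNamara \cite{McN21}. We do not settle the reachability conjecture, and none of our results assumes it.

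Parts of Theorem \ref{Thm: Newton} are known in special directions. The lexicographic vertex is the string datum (\cite{K93,Kav15}). For the directions that come from seeds, (b) and (c) correspond to Qin's pointedness of the dual canonical basis (\cite{Qin20}). The analogues of (a) for Mirkovi\'c--Vilonen polytopes are in \cite{TW16,BKK21}. For theta functions, Cheung, Magee, Mandel and Muller \cite{CMMM25} proved a valuative independence theorem in all directions, which is the counterpart of (c). What is new here is the treatment of all directions for the dual canonical basis and for simple modules. This is essential, because we have no control over the direction in which a real element satisfies the vertex condition.

There are three ingredients. The first is a factorization of permutations, which shows that a simple $R$-module is a highest weight module for every generic linear order. It extends the theory of extremal words (\cite{KR11}), and Lusztig's folding carries it over to $\Gup(\infty)$. The second is Lusztig's Frobenius splitting, which gives (d). The third is a result of Lee and Park on the product $\eta_w(x)x$. We turn it into a positive lower bound for the Poisson bracket of two support functions, and integration by parts then produces the required vertex.

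Sections \ref{Sec: prelim} and \ref{Sec: twist} collect the results that we quote. Section \ref{Sec: Newton} proves the theorem on Newton polytopes, and Section \ref{Sec: real} proves the criterion for reality. Section \ref{Sec: modules} is devoted to real modules, and Section \ref{Sec: ex} works out two examples.

\vskip 1em
\textbf{Convention}.
\bna
\item We write $x\eqq y$ if $x=q^ky$ for some $k\in\Z$.
\item A basis element \emph{occurs} in $f$ if its coefficient in $f$ is nonzero.
\item $\bfe_1,\ldots,\bfe_r$ is the standard basis of $\Z^r$. We identify $\R^r$ with its dual.
\ee

\section{Preliminaries}\label{Sec: prelim}

\subsection{Quantum groups and crystals}
We follow the conventions of \cite[Section 2]{LP26}. Let $I$ be the index set of $\cmC$, and let $\al_i$ be the simple roots, with $(\al_i,\al_i)\in2\Z_{>0}$. We denote by $\langle\ ,\ \rangle$ the pairing between $A_q(\n)$ and $U_q^-(\g)$. For a word $\bfi=(i_1,\ldots,i_r)\in I^r$, not necessarily reduced, and $\bfa\in\Z^r$, put $|\bfa|:=\sum_ka_k\al_{i_k}$. If $\bfa\in\Z_{\ge0}^r$, put
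$$
c_\bfa(f):=\bigl\langle f,\,f_{i_1}^{(a_1)}\cdots f_{i_r}^{(a_r)}\bigr\rangle\qquad\text{for }f\in A_q(\n).
$$

The \emph{string datum} $\STR_\bfi(b)=(a_k)$ of $b\in B(\infty)$ is defined by $b_1=b$, $a_k=\ep_{i_k}(b_k)$ and $b_{k+1}=\te_{i_k}^{a_k}b_k$. We say that $\bfi$ \emph{exhausts} $b$ if $b_{r+1}$ is the highest weight element $\one$. In this case $\STR_\bfi(b)$ determines $b$. The word $\bfi$ is \emph{long for $\beta$} if it exhausts every element of weight $-\beta$. Any word becomes long for $\beta$ after enough letters are appended.

For $k\in\Z_{>0}$, the \emph{multiple} $b^{[k]}$ is the image of $b$ under Kashiwara's similarity map (\cite[Theorem 3.2]{K96}). It satisfies $\STR_\bfi(b^{[k]})=k\,\STR_\bfi(b)$ for every $\bfi$.

\subsection{Quiver Hecke algebras}
Let $R=\bigoplus_\beta R(\beta)$ be a quiver Hecke algebra of type $\cmC$, over any field $\bR$ and with any choice of the defining polynomials (\cite{KL09,KL11,R08}). Its generators are denoted by $e(\nu)$, $x_k$ and $\tau_k$. All modules are graded and, except for affinizations, finite-dimensional. The Grothendieck ring of $R$-modules under the convolution $\circ$ is an integral form of $A_q(\n)$. The self-dual simple modules $\cL(b)$ are indexed by $B(\infty)$ (\cite{LV11}).

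Choose any reduced expression for each $u\in\mathfrak S_n$, and let $\tau_u$ be the corresponding product of the $\tau_k$. Then $e(\mu)R(\beta)e(\nu)$ is spanned by the elements
\begin{equation}\label{Eq: span}
\tau_u\,x_1^{m_1}\cdots x_n^{m_n}e(\nu)\qquad\text{with }u\nu=\mu .
\end{equation}

For $\bfa\in\Z_{\ge0}^r$, let $e(\bfa)$ be the idempotent of the word $i_1^{a_1}\cdots i_r^{a_r}$, and set
$$
R_\bfa:=R(a_1\al_{i_1})\otimes\cdots\otimes R(a_r\al_{i_r})\subset e(\bfa)Re(\bfa).
$$
This is a product of nil Hecke algebras, so it has a single simple module up to grading shift. For an $R$-module $M$, the graded multiplicity of that simple module in $e(\bfa)M$ is $c_\bfa([M])$.

\begin{lemma}[\cite{K93,KL09,LV11}]\label{Lem: string}
Suppose that $\bfi$ exhausts $b$, and let $f$ be $\Gup(b)$ or $[\cL(b)]$. The lexicographically largest $\bfa$ with $c_\bfa(f)\ne0$ is $\STR_\bfi(b)$, and $c_\bfa(f)=1$ for this $\bfa$.
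\end{lemma}

\subsection{Folding and Frobenius splitting}
By \cite[Proposition 14.1.2]{Lus93}, the Cartan datum comes from a graph with an automorphism $\sigma$. The set $I$ is the set of $\sigma$-orbits of vertices, and no edge joins two vertices of one orbit. Given $\bfi$ and $\bfa$, let $\tilde\bfi$ be obtained by replacing each $i_k$ with a list of the vertices in this orbit. Let $\tilde\bfa$ be obtained by repeating $a_k$ accordingly.

\begin{prop}[{\cite[Chapters 12--14]{Lus93}}]\label{Prop: folding}
There is an injection $b\mapsto\tilde b$ from $B(\infty)$ to the $\sigma$-fixed part of the crystal of the graph with the following property. Let $m$ and $\tilde m$ be the coefficients of $q^n$ in $c_\bfa(\Gup(b))$ and $c_{\tilde\bfa}(\Gup(\tilde b))$. Then $|m|\le\tilde m$, with equality if $\tilde m=1$.
\end{prop}

Indeed, $\tilde m$ is the dimension of a multiplicity space of a simple perverse sheaf in a flag complex. Up to a root of unity, $m$ is the trace of an automorphism of finite order of this space.

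\begin{prop}[{\cite[Theorem 35.1.8]{Lus93}}]\label{Prop: Frob}
Let $p$ be a sufficiently large prime and $\zeta$ a primitive $p$-th root of unity. There is a $\Q(\zeta)$-algebra homomorphism $\mathrm{Fr}'$ from the specialization of $U_q^-(\g)$ at $q=1$ to its specialization at $q=\zeta$ such that $\mathrm{Fr}'(f_i^{(n)})=f_i^{(pn)}$.
\end{prop}

The hypothesis on odd cycles in \cite[35.1.2]{Lus93} is not needed here. The source of $\mathrm{Fr}'$ is presented by the Serre relations, and each of these is checked in rank two.

\section{Quantum twist automorphisms}\label{Sec: twist}

\subsection{Localization}
Let $w\in\weyl$. Passing to a subdiagram, we assume that every $s_i$ appears in $w$. Let $B(w)\subset B(\infty)$ be the index set of $\Gup(w)$, and let $\cC_w$ be the category of $R$-modules which categorifies $A_q(\n(w))$. Its simple modules are the $\cL(b)$ with $b\in B(w)$. A reduced word $\bfi$ of $w$ exhausts every $b\in B(w)$ (\cite{Kim12}).

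The \emph{frozen} elements are the minors $\qmD(w\La,\La)$ with $\La$ dominant. They $q$-commute with all homogeneous elements of $A_q(\n(w))$, and they are classes of simple modules. Multiplication by a frozen element maps each of the two bases into itself, up to powers of $q$. Inverting the frozen elements gives an algebra $\tA_q(\n(w))$, with a dual bar-invariant basis $\tGup(w)$ (\cite{KiOy21}). It is categorified by a rigid abelian monoidal category $\tcC_w$ (\cite{KKOP21,KKOP23}). The localized crystal $\LB(w)$ indexes both $\tGup(w)$ and the simple objects of $\tcC_w$. The string datum, the PBW datum $\PBW_\bfi$ and the multiples extend to $\LB(w)$ by linearity in the frozen exponents. Both data are multiplied by $k$ under $b\mapsto b^{[k]}$ (\cite[Remark 4.8]{LP26}).

\subsection{Quantum twist automorphism}
The twist $\eta_w$ is a $\Q(q)$-algebra automorphism of $\tA_q(\n(w))$ which permutes $\tGup(w)$, negates weights and inverts the frozen elements up to powers of $q$ (\cite[Theorem 6.1]{KiOy21}). Let $\cdual_w$ be the permutation of $\LB(w)$ induced by $\eta_w^{-1}$. Let $\dual_w$ be the right dual functor of $\tcC_w$, so that a simple object $X$ has surjections $X\circ\dual_wX\to\one$ and $\dual_w^{-1}X\circ X\to\one$.

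\begin{theorem}[{\cite[Theorem B.22]{IO21}, \cite[Proposition 1.4, Theorem 3.3]{JP25}; see \cite[Section 3]{LP26}}]\label{Thm: dual}
Let $b\in\LB(w)$ and let $\bfi$ be a reduced word of $w$.
\bni
\item Up to a grading shift, $\dual_w\cL(b)\simeq\cL(\cdual_wb)$. Its class is $\eta_w^{-1}[\cL(b)]$ up to a power of $q$.
\item $\STR_\bfi(\cdual_wb)=-M_\bfi N_\bfi\,\PBW_\bfi(b)$.
\ee
\end{theorem}

Here $(N_\bfi\bfa)_k=a_k-a_{k^+}$, where $k^+$ is the next position of the letter $i_k$, and $a_{k^+}=0$ if there is none. The matrix $M_\bfi$ is upper triangular, with $(k,l)$ entry $\langle h_{i_k},s_{i_{k+1}}\cdots s_{i_l}\La_{i_l}\rangle$ for $k\le l$.

\begin{prop}[{\cite[Proposition A.6]{LP26}}]\label{Prop: LP}
If $x\in\Gup(w)$ is real of weight $-\beta$, then
$$
q^{-(\beta,\beta)/2}\,\eta_w(x)\,x\ \in\ 1+\sum_{y\in\tGup(w)}q^{1/2}\Z[q^{1/2}]\,y .
$$
\end{prop}

\section{Newton polytopes}\label{Sec: Newton}

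Throughout this section, $\bfi\in I^r$ is an arbitrary word.

\subsection{Feigin homomorphisms}
Define a skew-symmetric form on $\R^r$ by
$$
\omega(\bfa,\bfb):=\sum_{k<l}(\al_{i_k},\al_{i_l})(a_kb_l-a_lb_k).
$$
Let $\mathcal T_\bfi$ be the quantum torus over $\Q(q)$ with basis $\{t^\bfa\}_{\bfa\in\Z^r}$ and product
\begin{equation}\label{Eq: torus}
t^\bfa t^\bfb=q^{(\omega(\bfa,\bfb)-(|\bfa|,|\bfb|))/2}\,t^{\bfa+\bfb}.
\end{equation}
By the shuffle formula, the \emph{Feigin map}
$$
\Phi=\Phi_\bfi\colon A_q(\n)\to\mathcal T_\bfi,\qquad f\mapsto\sum_\bfa c_\bfa(f)\,t^\bfa,
$$
is an algebra homomorphism (\cite{Ber96,Rup15}).

\begin{definition}
\bni
\item The \emph{Newton polytope} $\Newt(f)$ is the convex hull of the exponents of $\Phi(f)$. It is empty if $\Phi(f)=0$.
\item A vector $\theta\in\R^r$ is \emph{generic} if it does not vanish on $\Z^r\setminus\{0\}$. If $\Phi(f)\ne0$, we then denote by $v_\theta(f)$ the exponent at which $\theta$ is largest. The corresponding term of $\Phi(f)$ is the \emph{$\theta$-leading term} of $f$.
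\item A family of elements with nonzero images under $\Phi$ is \emph{separated} if $v_\theta$ is injective on it for every generic $\theta$.
\ee
\end{definition}

The points $v_\theta(f)$ are exactly the vertices of $\Newt(f)$. Leading terms are multiplicative, so $\Newt(fg)=\Newt(f)+\Newt(g)$. On a finite set of exponents, the lexicographic order is induced by a generic $\theta$.

\begin{lemma}\label{Lem: separated}
Let $f=\sum_sm_sf_s$ be a finite combination of a separated family, with all $m_s\ne0$. Then the $\theta$-leading term of $f$ is that of $m_sf_s$ for exactly one $s$. Moreover, $\Newt(f_s)\subset\Newt(f)$ for all $s$.
\end{lemma}
\begin{proof}
The numbers $\theta(v_\theta(f_s))$ are distinct, so the term giving the largest one is not cancelled. Hence the support function of each $\Newt(f_s)$ is at most that of $\Newt(f)$ on a dense set.
\end{proof}

\subsection{Vertices}
Let $\Delta_\bfi$ be the monoid generated by the vectors $\bfe_l-\bfe_k$ with $k<l$ and $i_k=i_l$. We call $\theta\in\R^r$ \emph{admissible} if it does not vanish on $\Delta_\bfi\setminus\{0\}$. Generic vectors are admissible. The weaker notion is needed for folding.

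Let $|\bfa|=|\bfb|$ have height $n$, and let $u\in\mathfrak S_n$ carry the word of $\bfa$ to the word of $\bfb$. The vector $\bfa$ cuts $\{1,\ldots,n\}$ into consecutive blocks of sizes $a_1,\ldots,a_r$, and likewise for $\bfb$. Let $k(s)$ be the number of the $\bfa$-block containing $s$, and $l(s)$ the number of the $\bfb$-block containing $u(s)$. Then $i_{k(s)}=i_{l(s)}$. Put
$$
\bfc^+:=\sum_s\bfe_{\max(k(s),l(s))},\qquad\bfc^-:=\sum_s\bfe_{\min(k(s),l(s))}.
$$

\begin{lemma}\label{Lem: factor}
\bni
\item We have $\bfc^++\bfc^-=\bfa+\bfb$ and $\bfc^+-\bfc^-\in\Delta_\bfi$. If $\bfc^+=\bfc^-$, then $\bfa=\bfb$ and $u$ preserves the blocks.
\item For either sign, there is a factorization $u=u''u'$ with $\ell(u)=\ell(u'')+\ell(u')$ such that $u'$ carries the word of $\bfa$ to the word of $\bfc^\pm$.
\ee
\end{lemma}
\begin{proof}
(i) The first two assertions are clear. Since $\sum_pp\,(c^+_p-c^-_p)=\sum_s|k(s)-l(s)|$, the equality $\bfc^+=\bfc^-$ forces $k=l$.

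(ii) Set $p(s)=\max(k(s),l(s))$ for the sign $+$, and use the minimum for the sign $-$. Let $u'$ sort the positions by the value of $p$, keeping the original order in case of a tie. It carries the word of $\bfa$ to that of $\bfc^\pm$. Suppose that $s<s'$ and $u(s)<u(s')$. Then $k(s)\le k(s')$ and $l(s)\le l(s')$. Hence $p(s)\le p(s')$, and so $u'(s)<u'(s')$. Thus every inversion of $u'$ is an inversion of $u$, which is the required additivity of lengths.
\end{proof}

\begin{prop}\label{Prop: highest}
Let $\theta$ be admissible, and let $L$ be a self-dual simple $R$-module with $\Phi([L])\ne0$. Among the exponents of $\Phi([L])$, the function $\theta$ is largest at a single point $\bfa$. We have $c_\bfa([L])=1$, and $\bfa$ determines $L$ up to isomorphism.
\end{prop}
\begin{proof}
Let $L$ be an $R(\beta)$-module, and let $m$ be the largest value of $\theta$ on the exponents. Let $J\subset R(\beta)$ be the two-sided ideal generated by the $e(\bfc)$ with $\theta(\bfc)>m$. Then $JL=0$. Take $\bfa,\bfb$ with $|\bfa|=|\bfb|=\beta$ and $\theta(\bfa)=\theta(\bfb)=m$. We claim that
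\begin{equation}\label{Eq: corner}
e(\bfb)R(\beta)e(\bfa)\subset
\begin{cases}
J&\text{if }\bfa\ne\bfb,\\
R_\bfa+J&\text{if }\bfa=\bfb.
\end{cases}
\end{equation}
Consider a permutation $u$ appearing in \eqref{Eq: span}. If $\bfc^+=\bfc^-$, then $\bfa=\bfb$ and the corresponding elements lie in $R_\bfa$. Otherwise $\theta(\bfc^+)\ne\theta(\bfc^-)$ by admissibility. The sum of these two numbers is $2m$, so one of them exceeds $m$. Let $\bfc$ be the corresponding vector, and choose the reduced expression of $u$ according to Lemma \ref{Lem: factor} (ii). Then
$$
\tau_ue(\bfa)=\tau_{u''}\,e(\bfc)\,\tau_{u'}e(\bfa)\in J .
$$
This proves \eqref{Eq: corner}.

If $e(\bfa)L$ and $e(\bfb)L$ are both nonzero, then $e(\bfb)R(\beta)e(\bfa)$ acts nontrivially on the simple module $L$. Hence $\bfa=\bfb$. Moreover, $e(\bfa)L$ is simple over $e(\bfa)R(\beta)e(\bfa)$, and therefore over $R_\bfa$ by \eqref{Eq: corner}. So $c_\bfa([L])$ is a power of $q$, and it is $1$ by self-duality.

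Finally, $J$ depends only on $\bfa$, and $e(\bfa)(R(\beta)/J)e(\bfa)$ is a quotient of $R_\bfa$. It has at most one simple module up to shift. Hence at most one simple $R(\beta)/J$-module, up to shift, is not annihilated by $e(\bfa)$.
\end{proof}

\begin{prop}\label{Prop: G separated}
The elements of $\Gup(\infty)$ with nonzero image under $\Phi$ form a separated family.
\end{prop}
\begin{proof}
Let $\theta$ be generic. Define $\tilde\theta$ on the positions of $\tilde\bfi$ by giving the value $\theta_k/|i_k|$ to each position coming from $i_k$. Here $|i_k|$ is the size of the orbit. Then $\tilde\theta(\tilde\bfa)=\theta(\bfa)$.

For a nonzero $\delta\in\Delta_{\tilde\bfi}$, we have $\tilde\theta(\delta)=\theta(\bar\delta)$, where $\bar\delta_k\in\Q$ is the average of $\delta$ over the positions coming from $i_k$. Since $\sum_kk\,\bar\delta_k>0$, the vector $\bar\delta$ is nonzero. Thus $\tilde\theta$ is admissible.

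Suppose that $\Phi(\Gup(b))\ne0$. By Proposition \ref{Prop: folding}, we also have $\Phi_{\tilde\bfi}(\Gup(\tilde b))\ne0$. The element $\Gup(\tilde b)$ is the class of a simple module over a symmetric quiver Hecke algebra of characteristic zero (\cite{VV11,R12}). By Proposition \ref{Prop: highest}, it has a unique $\tilde\theta$-maximal exponent. This exponent has coefficient $1$ and determines $\tilde b$.

The generators belonging to one orbit commute, and $\Gup(\tilde b)$ is fixed by $\sigma$. Hence the set of exponents is $\sigma$-stable. As $\tilde\theta$ is $\sigma$-invariant, the maximal exponent has the form $\tilde\bfa$. Proposition \ref{Prop: folding} now gives $c_\bfa(\Gup(b))=\pm1$, and $\theta(\bfa')<\theta(\bfa)$ for every other exponent $\bfa'$ of $\Phi(\Gup(b))$. So $v_\theta(\Gup(b))=\bfa$, and this vector determines $b$.
\end{proof}

\subsection{Independence and saturation}

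\begin{theorem}\label{Thm: Newton}
Let $\bfi$ be any word, $R$ any quiver Hecke algebra of type $\cmC$, and $b\in B(\infty)$.
\bni
\item $\Newt(\Gup(b))=\Newt([\cL(b)])$. We denote this polytope by $\Newt(b)$, and its vertex in a generic direction $\theta$ by $v_\theta(b)$.
\item Every vertex of $\Newt(b)$ has coefficient $1$ in $\Phi(\Gup(b))$ and in $\Phi([\cL(b)])$.
\item For generic $\theta$, the map $v_\theta$ is injective on $\{b\mid\Newt(b)\ne\emptyset\}$.
\item $\Newt(b^{[k]})=k\,\Newt(b)$ for all $k\in\Z_{>0}$.
\ee
\end{theorem}
\begin{proof}
Assertion (iii) follows from (i) and Proposition \ref{Prop: highest}. If letters are appended to $\bfi$, the old polytope is the face of the new one on which the new coordinates vanish, and the coefficients on this face do not change. So, for the other assertions, we may assume that $\bfi$ is long for any given finite set of weights. In these weights both bases are separated, by Lemma \ref{Lem: string} and Propositions \ref{Prop: highest} and \ref{Prop: G separated}.

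(i), (ii) Write
$$
\Gup(b)=\sum_{b'}m_{b,b'}[\cL(b')],\qquad[\cL(b')]=\sum_{b''}n_{b',b''}\Gup(b'').
$$
Since $\sum_{b'}m_{b,b'}n_{b',b}=1$, there is $b'$ with $m_{b,b'}n_{b',b}\ne0$. Applying Lemma \ref{Lem: separated} to both expansions, we get $\Newt([\cL(b')])=\Newt(\Gup(b))$. The lexicographic vertices agree, so $b'=b$ by Lemma \ref{Lem: string}. This proves (i).

By Lemma \ref{Lem: separated} and Proposition \ref{Prop: highest}, the $\theta$-leading term of $\Gup(b)$ is then $m_{b,b}\,t^{v_\theta(b)}$ for every generic $\theta$. The lexicographic order gives $m_{b,b}=1$, and (ii) follows.

(iv) Fix $k$ and a prime $p>k$ as in Proposition \ref{Prop: Frob}. Assume that $\bfi$ is long for $-j\wt(b)$ for all $j\le p$. Fix a generic $\theta$ and put $h(j):=\theta(v_\theta(b^{[j]}))$.

Comparison of lexicographic leading terms shows that $\Gup(b^{[j+j']})$ occurs in $\Gup(b^{[j]})\Gup(b^{[j']})$. By Lemma \ref{Lem: separated},
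\begin{equation}\label{Eq: subadd}
h(j+j')\le h(j)+h(j')\qquad\text{for }j+j'\le p .
\end{equation}

Now specialize $\Gup(b^{[p]})$ at $q=\zeta$, and let $f$ be its composition with $\mathrm{Fr}'$. This is an element of the specialization of $A_q(\n)$ at $q=1$, with coefficients in $\Q(\zeta)$, and
$$
c_\bfa(f)=c_{p\bfa}(\Gup(b^{[p]}))\big|_{q=\zeta}.
$$
Thus $p\Newt(f)\subset\Newt(b^{[p]})$, and the lexicographic vertex of $\Newt(f)$ is $\STR_\bfi(b)$. By (ii), the dual canonical basis keeps its Newton polytopes at $q=1$, so it remains separated. Lemma \ref{Lem: separated} shows that $\Gup(b)|_{q=1}$ occurs in $f$, and hence that $\Newt(b)\subset\Newt(f)$. Together with \eqref{Eq: subadd}, this gives
$$
p\,h(1)\le h(p)\le h(k)+(p-k)h(1)\le p\,h(1).
$$
Therefore $h(k)=k\,h(1)$ for every generic $\theta$.
\end{proof}

The comparison of two bases through their leading terms, used for (i), is an instance of the Jordan--H\"older bijections of \cite{BG24}. Comparing the leading terms of a product, we also obtain a multiplicity one statement.

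\begin{corollary}\label{Cor: mult one}
Let $\theta$ be generic, and let $b,b'$ have nonempty polytopes. There is a unique $b''$ with $v_\theta(b'')=v_\theta(b)+v_\theta(b')$. For every $R$, the module $\cL(b'')$ is a composition factor of $\cL(b)\circ\cL(b')$ of multiplicity one. Its grading shift is the coefficient of $\Gup(b'')$ in $\Gup(b)\Gup(b')$.
\end{corollary}

\section{Real and imaginary elements}\label{Sec: real}

From now on, $w$ is as in Section \ref{Sec: twist}, $\bfi$ is a reduced word of $w$, and $\eta:=\eta_w$.

\subsection{The twist polytope}
We first recall why the image of a frozen element is a monomial. For dominant $\La$ we have
$$
c_\bfa(\qmD(w\La,\La))=(u_{w\La},f_{i_1}^{(a_1)}\cdots f_{i_r}^{(a_r)}u_\La).
$$
Put $w'=s_{i_1}w$. The vector $f_{i_2}^{(a_2)}\cdots f_{i_r}^{(a_r)}u_\La$ lies in the Demazure module $U_q^+(\g)u_{w'\La}$ (\cite{K93A}). If the pairing is nonzero, its weight is on the $\al_{i_1}$-string from $w\La$ to $w'\La$, so it equals $w'\La$. This determines $a_1$, and induction gives $\Phi(\qmD(w\La,\La))=t^S$ for some $S\in\Z^r$.

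Hence $\Phi$ extends to $\tA_q(\n(w))$. Clearing denominators, we see that $\tGup(w)$ and the classes of simple objects of $\tcC_w$ are separated families, and that Theorem \ref{Thm: Newton} (i), (iv) hold for $b\in\LB(w)$. In particular, $\Phi$ is injective on $\tA_q(\n(w))$. The dual bar involution acts on $\mathcal T_\bfi$ by inverting $q$ and fixing each $t^\bfa$. So the vertices of an element of $\tGup(w)$ still have coefficient $1$.

\begin{definition}
The \emph{twist polytope} of a nonzero $f\in\tA_q(\n(w))$ is
$$
\Sigma(f):=\Newt(f)+\Newt(\eta(f)).
$$
\end{definition}

\begin{lemma}\label{Lem: zero}
Let $x\in\tGup(w)$.
\bni
\item $0\in\Sigma(x)$.
\item Multiplying $x$ by a frozen element changes neither $\Sigma(x)$ nor the numbers $\omega(v_\theta(\eta(x)),v_\theta(x))$.
\ee
\end{lemma}
\begin{proof}
(i) Let $X$ be the simple object with the same label as $x$. By Theorem \ref{Thm: dual} (i), the class of $\dual_w^{-1}X\circ X$ has Newton polytope $\Sigma(x)$. It has $\one$ as a composition factor, so Lemma \ref{Lem: separated} applies.

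(ii) Let $t^S$ be the image of the frozen element. The polytopes of $x$ and $\eta(x)$ are translated by $S$ and $-S$. Since $t^S$ $q$-commutes with $\Phi(\eta(x)x)$, the function $\omega(S,\cdot)$ is constant on $\Sigma(x)$, and it vanishes there by (i). For $v=v_\theta(x)$ and $v'=v_\theta(\eta(x))$, we get
$$
\omega(v'-S,v+S)=\omega(v',v)-\omega(S,v+v')=\omega(v',v).\qedhere
$$
\end{proof}

\begin{lemma}\label{Lem: single}
Let $f\in\tA_q(\n(w))$ be nonzero, and suppose that $0$ is a vertex of $\Sigma(f)$. Then $f$ is a scalar multiple of an element of $\tGup(w)$.
\end{lemma}
\begin{proof}
Choose a generic $\theta$ with $v_\theta(f)+v_\theta(\eta(f))=0$. If $y\in\tGup(w)$ occurs in $f$, then $\eta(y)$ occurs in $\eta(f)$. By Lemmas \ref{Lem: zero} (i) and \ref{Lem: separated},
$$
0\le\theta(v_\theta(y))+\theta(v_\theta(\eta(y)))\le\theta(v_\theta(f))+\theta(v_\theta(\eta(f)))=0,
$$
where the second inequality holds for each summand separately. Hence $v_\theta(y)=v_\theta(f)$, and this determines $y$.
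\end{proof}

The next lemma is a statement of convex geometry. It holds for any skew-symmetric form $\omega$.

\begin{lemma}\label{Lem: flow}
Let $P,P'\subset\R^r$ be lattice polytopes with $0\in P+P'$. Denote by $v_\theta$ and $v'_\theta$ their vertices in a generic direction $\theta$. Then $\omega(v'_\theta,v_\theta)\le0$ for some generic $\theta$, or $0$ is a vertex of $P+P'$.
\end{lemma}
\begin{proof}
We show that $\omega(v'_\theta,v_\theta)$ cannot be positive for all generic $\theta$, which gives the first alternative. Suppose that it is. As there are finitely many vertices, it is then at least some $c>0$.

Let $u$ and $d$ be the support functions of $P$ and $P+P'$. They are Lipschitz, $d\ge0$ and $d(0)=0$. Almost everywhere we have $\nabla u=v_\theta$ and $\nabla d=v_\theta+v'_\theta$. Thus
$$
\omega(\nabla d,\nabla u)\ge c\qquad\text{almost everywhere.}
$$
Let $\psi(\theta)=e^{-\|\theta\|}$ and $\epsilon>0$, and put $\phi:=\psi\cdot\max(\epsilon-d,0)$. The function $\phi$ is Lipschitz, and it decays exponentially together with its gradient. Hence
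$$
\int_{\R^r}\omega(\nabla\phi,\nabla u)\,d\theta=0 .
$$
Indeed, for smooth $u$ this follows from integration by parts and the symmetry of second derivatives, and the general case follows by mollifying $u$. Expanding $\nabla\phi$, we obtain
$$
c\int_{d<\epsilon}\psi\ \le\ \int_{d<\epsilon}\psi\,\omega(\nabla d,\nabla u)\ =\ \int_{d<\epsilon}(\epsilon-d)\,\omega(\nabla\psi,\nabla u)\ \le\ \epsilon\,C\int_{d<\epsilon}\psi .
$$
The constant $C$ does not depend on $\epsilon$, because $\|\nabla\psi\|\le\psi$ and $\nabla u$ is bounded. The set $\{d<\epsilon\}$ is a neighborhood of $0$, so the integral of $\psi$ over it is positive. This is absurd for small $\epsilon$.
\end{proof}

\subsection{The criterion}

\begin{theorem}\label{Thm: main}
For $x\in\tGup(w)$, the following are equivalent:
\bna
\item $x$ is real,
\item for every generic $\theta$, either $v_\theta(\eta(x))+v_\theta(x)=0$ or $\omega(v_\theta(\eta(x)),v_\theta(x))>0$,
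\item $0$ is a vertex of $\Sigma(x)$,
\item every power of $x$ belongs to $\tGup(w)$ up to a power of $q$.
\ee
Moreover, the nonzero $f\in\tA_q(\n(w))$ for which $0$ is a vertex of $\Sigma(f)$ are exactly the nonzero scalar multiples of real elements.
\end{theorem}
\begin{proof}
(a) $\Rightarrow$ (b). By Lemma \ref{Lem: zero} (ii), we may assume that $x\in\Gup(w)$. Put $\beta=-\wt(x)$, $v=v_\theta(x)$ and $v'=v_\theta(\eta(x))$. Then $|v|=\beta=-|v'|$. By \eqref{Eq: torus}, the $\theta$-leading term of $z:=q^{-(\beta,\beta)/2}\eta(x)x$ is
$$
q^{\omega(v',v)/2}\,t^{v'+v}.
$$
The vertex coefficients of $\tGup(w)$ are $1$. So, by Lemma \ref{Lem: separated}, $q^{\omega(v',v)/2}$ is the coefficient in $z$ of the element $y\in\tGup(w)$ with $v_\theta(y)=v'+v$. If $v'+v\ne0$, then $y\ne1$, and Proposition \ref{Prop: LP} gives $\omega(v',v)>0$.

(b) $\Rightarrow$ (c). Apply Lemma \ref{Lem: flow} to $\Newt(x)$ and $\Newt(\eta(x))$, which is possible by Lemma \ref{Lem: zero} (i). If $\omega(v_\theta(\eta(x)),v_\theta(x))\le0$ for some generic $\theta$, then (b) says that the vertex of $\Sigma(x)$ in this direction is $0$. So (c) holds in either case.

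(c) $\Rightarrow$ (d). As $\eta$ is an algebra automorphism, $\Sigma(x^n)=n\,\Sigma(x)$. By Lemma \ref{Lem: single}, $x^n$ is a scalar multiple of a basis element. Comparing leading terms shows that the scalar is a power of $q$.

The implication (d) $\Rightarrow$ (a) is trivial. The last assertion follows from Lemma \ref{Lem: single} and the equivalence of (a) and (c).
\end{proof}

\begin{remark}\label{Rmk: stable}
Suppose that $x$ is fixed by $\eta$ up to frozen elements, so that $\Newt(\eta(x))=\Newt(x)+S$. Then $\omega(S,\cdot)$ is constant on $\Newt(x)$, and $-S/2\in\Newt(x)$ by Lemma \ref{Lem: zero} (i). Hence $\omega(v_\theta(\eta(x)),v_\theta(x))=0$ for all $\theta$. Thus the stable imaginary elements of \cite{LP26} lie on the boundary of the inequality in (b).
\end{remark}

\subsection{Consequences for crystals}
We call $b\in\LB(w)$ real or imaginary according as $\Gup(b)$ is.

\begin{corollary}\label{Cor: multiples}
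Let $b\in\LB(w)$ and $k\in\Z_{>0}$. Then $b$ is imaginary if and only if $b^{[k]}$ is imaginary.
\end{corollary}
\begin{proof}
By Theorem \ref{Thm: dual} (ii), $\cdual_w$ commutes with taking multiples, and hence so does its inverse. Theorem \ref{Thm: Newton} (iv) gives $\Sigma(\Gup(b^{[k]}))=k\,\Sigma(\Gup(b))$. Now use Theorem \ref{Thm: main} (c).
\end{proof}

\begin{corollary}\label{Cor: crystal}
For $b\in B(w)$, set $\bfs:=\STR_\bfi(b)$ and $\bfm:=M_\bfi N_\bfi\,\PBW_\bfi(b)$. If
$$
\bfm\ne\bfs\qquad\text{and}\qquad\omega(\bfm,\bfs)\le0,
$$
then $b$ is imaginary.
\end{corollary}
\begin{proof}
Let $x=\Gup(\cdual_wb)$. Then $\eta(x)=\Gup(b)$, so $x$ is real if and only if $b$ is. The lexicographic vertices of $\eta(x)$ and $x$ are $\bfs$ and $-\bfm$, by Lemma \ref{Lem: string} and Theorem \ref{Thm: dual} (ii). Since $\omega(\bfs,-\bfm)=\omega(\bfm,\bfs)$, condition (b) of Theorem \ref{Thm: main} fails.
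\end{proof}

\section{Real modules over quiver Hecke algebras}\label{Sec: modules}

A simple module $X$ is \emph{real} if $X\circ X$ is simple. It is \emph{affreal} if it also admits an \emph{affinization} $\widehat X$ in the sense of \cite{KP18}. In particular, $\widehat X$ is a graded $R[z]$-module, free over $\bR[z]$, with $\deg z>0$ and $\widehat X/z\widehat X\simeq X$. If $R$ is symmetric, all real modules are affreal.

We use the following facts for an affreal $X$ and a simple $Y$ (\cite{KP18}, \cite[Section 3]{KKOP21}; see also \cite[Section 2.3]{LP26}).
\bna
\item There is an injective homomorphism $\widehat{\mathbf r}\colon Y\circ\widehat X\to\widehat X\circ Y$, homogeneous of degree $\La(Y,X)$. The image of its reduction modulo $z$ is the head $H$ of $Y\circ X$, which is simple.
\item $\La(H,X)=\La(Y,X)$.
\ee

\begin{theorem}\label{Thm: QHA}
Let $R$ be any quiver Hecke algebra of type $\cmC$. Let $b\in B(w)$ and $X:=\cL(b)$.
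\bni
\item If $\Gup(b)$ is real, then $[X]=\Gup(b)$ and all convolution powers of $X$ are simple. For each simple $M\in\cC_w$, the socle and the head of $X\circ M$ are simple and have multiplicity one.
\item If $X$ is affreal, then $\Gup(b)$ is real.
\ee
\end{theorem}
\begin{proof}
Put $x=\Gup(b)$.

(i) By Theorems \ref{Thm: Newton} (i) and \ref{Thm: dual} (i), we have $\Sigma([X])=\Sigma(x)$. Theorem \ref{Thm: main} and Lemma \ref{Lem: single} show that $[X]$ is a multiple of a single element of $\tGup(w)$. Comparing leading terms, we get $[X]=x$. The element $x^n\eqq\Gup(b^{[n]})$ is also real, so $[X^{\circ n}]\eqq[\cL(b^{[n]})]$. Hence $X^{\circ n}$ is simple.

Choose a generic $\theta$ with $v_\theta(\eta(x))=-v_\theta(x)$. Let $N$ be a simple submodule of $X\circ M$. By adjunction there is a nonzero morphism $\dual_w^{-1}X\circ N\to M$ in $\tcC_w$. By Lemma \ref{Lem: separated},
$$
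\theta(v_\theta([M]))\le\theta(v_\theta([N]))-\theta(v_\theta(x)).
$$
The opposite inequality holds because $N$ is a composition factor of $X\circ M$. So $v_\theta([N])=v_\theta(x)+v_\theta([M])$, and $N$ is the factor of multiplicity one given by Corollary \ref{Cor: mult one}. This proves the assertion on the socle.

The element $\eta^{-1}(x)$ is real as well. So there is a generic $\theta'$ with $v_{\theta'}(\eta^{-1}(x))=-v_{\theta'}(x)$. A simple quotient $N$ of $X\circ M$ gives a nonzero morphism $M\to\dual_wX\circ N$, and the same argument applies with $\theta'$.

(ii) We verify condition (b) of Theorem \ref{Thm: main}. Clearing denominators in the evaluation morphism $\dual_w^{-1}X\circ X\to\one$, we obtain a surjection $Y\circ X\to F$ in $\cC_w$. Here $F$ is a frozen module and $Y\simeq F\circ\dual_w^{-1}X$ is simple. Write $\Phi([F])\eqq t^S$. Let $\theta$ be generic, $v=v_\theta(x)$ and $v'=v_\theta(\eta(x))$. Then $v_\theta([Y])=v'+S$.

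Since $q^{\La(F,X)}[F][X]=[X][F]$, formula \eqref{Eq: torus} gives
$$
\La(Y,X)=\La(F,X)=-\omega(S,v).
$$
Put $\bfc=v'+S+v$. The $R_\bfc$-modules $e(\bfc)(Y\circ X)$ and $e(\bfc)(X\circ Y)$ are simple, because $\bfc$ is the $\theta$-leading exponent of both products. By \eqref{Eq: torus}, the grading shift of the first exceeds that of the second by $\omega(v'+S,v)$.

The restriction of $\widehat{\mathbf r}$ to $e(\bfc)(Y\circ\widehat X)$ is nonzero. Let $z^k$ be the largest power of $z$ dividing it. After division by $z^k$ and reduction modulo $z$, it becomes an isomorphism between these two simple modules, of degree $\La(Y,X)-k\deg z$. Hence
$$
k\deg z=\omega(v'+S,v)+\La(Y,X)=\omega(v',v).
$$
If $k>0$, then $\omega(v',v)>0$. If $k=0$, then $e(\bfc)$ does not annihilate the image $F$ of the reduction of $\widehat{\mathbf r}$. So $\bfc=S$, that is, $v'+v=0$.
\end{proof}

\begin{corollary}
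Let $R$ be symmetric, over a field of any characteristic. For $b\in B(w)$, the module $\cL(b)$ is real if and only if $0$ is a vertex of $\Sigma(\Gup(b))$. In particular, the real simple modules of $\cC_w$ and their characters do not depend on the field.
\end{corollary}

\section{Examples}\label{Sec: ex}

We apply Corollary \ref{Cor: crystal} in two cases.

\subsection{Type $G_2$}
Let $(\al_1,\al_1)=6$, $(\al_2,\al_2)=2$ and $\bfi=(1,2,1,2,1,2)$. Leclerc's element $b=\tf_2\tf_1\tf_2\one$ has PBW datum $(0,1,0,0,0,1)$ (\cite[Section 7.4]{LP26}) and string datum $\bfs=(0,1,1,1,0,0)$. We have $N_\bfi\PBW_\bfi(b)=\bfe_2-\bfe_4+\bfe_6$, so
$$
\bfm=(1,1,0,0,0,0)-(1,2,1,1,0,0)+(0,1,1,2,1,1)=(0,0,0,1,1,1).
$$
Then
$$
\omega(\bfm,\bfs)=-(\al_2,\al_1+2\al_2)-(\al_1,\al_1+2\al_2)-(\al_2,\al_1+\al_2)=-1-0+1=0 .
$$
Thus $b$ is imaginary, and there is no need to expand its square.

\subsection{Indefinite type of rank two}
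Let $(\al_1,\al_1)=(\al_2,\al_2)=2$ and $(\al_1,\al_2)=-m$ with $m\ge3$. Let $\bfi=(1,2,1,2)$, and let $b$ have PBW datum $(1,0,0,1)$. Put $A=m^3-2m$ and $B=m^2-1$. The fourth dual PBW vector has label $\tf_1^A\tf_2^B\one$, and
$$
b=\tf_1^{\,*}\tf_1^A\tf_2^B\one=\tf_1^A\tf_2^B\tf_1\one .
$$
Hence $\bfs=(A,B,1,0)$ and $\bfm=(A-m+1,\,B-1,\,m,\,1)$, which gives
$$
\omega(\bfm,\bfs)=2(2-m)<0 .
$$
By Corollaries \ref{Cor: crystal} and \ref{Cor: multiples}, all $b^{[k]}$ are imaginary. By Remark \ref{Rmk: stable}, none of them is $\cdual_w$-stable in the sense of \cite{LP26}.

\end{document}
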